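\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\usepackage[colorlinks]{hyperref}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\numberwithin{equation}{section}

\newcommand{\Zz}{\mathbf{Z}}
\newcommand{\Qq}{\mathbf{Q}}
\newcommand{\Cc}{\mathbf{C}}
\newcommand{\Ff}{\mathbf{F}}
\newcommand{\Aa}{\mathbf{A}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\Ee}{\mathbf{E}}
\newcommand{\Ql}{\overline{\Qq}_{\ell}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sW}{\mathscr{W}}
\DeclareMathOperator{\ac}{ac}
\DeclareMathOperator{\pr}{pr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
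\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Stratification for arbitrary moduli]{Stratification of exponential sums in families for arbitrary moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a stratification theorem for exponential sums on a family of schemes over $\Zz$ which holds for every modulus, every Dirichlet character and every member of the family. The strata are defined by the $p$-adic valuations of one finite set of integral polynomials. The estimate is best possible: replacing the sum by its maximum on each stratum increases its mean square by at most a constant factor for each prime dividing the modulus. This extends the theorems of Fouvry--Katz and Bonolis--Kowalski--Woo, which concern prime moduli.

As an application, we obtain square-root cancellation modulo any $q$, on average over any box of frequencies with sides at least $\sqrt q$.
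\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{General context}

Let $V$ be a locally closed subscheme of $\Aa^n_\Zz$, with a function $f$ and an invertible function $g$. Poisson summation modulo an integer $q$, in the circle method or in a sieve, produces the sums
\begin{equation}\label{eq-sum}
\sum_{x\in V(\Zz/q\Zz)}\chi(g(x))\psi(f(x)+h\cdot x),
\end{equation}
where $\chi$ is a Dirichlet character and $\psi$ a primitive additive character modulo $q$. By Parseval's identity, their mean square over $h$ is $|V(\Zz/q\Zz)|$. So the frequencies $h$ for which square-root cancellation fails by a factor $\lambda$ have density at most $\lambda^{-2}$. This is of little use when $h$ is confined to a short box, or is fixed while $q$ varies. One then needs to know \emph{where} the bad frequencies are. For prime moduli, the answer comes from work of Katz and Laumon~\cite{KL}, Fouvry~\cite{F}, and Fouvry and Katz~\cite[Th.\,1.1]{FK}.

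\begin{theorem}[Fouvry--Katz]\label{th-fk}
Suppose that $\dim V_\Cc\leq d$. There are a constant $C$ and closed subschemes $X_1\supset\dots\supset X_n$ of $\Aa^n_\Zz$, with $X_j$ of relative dimension at most $n-j$, such that the sum \eqref{eq-sum} has modulus at most $Cp^{(d+j-1)/2}$ whenever $q=p$ is a large prime and $h\notin X_j(\Ff_p)$.
\end{theorem}

Bonolis, Kowalski and Woo~\cite[Th.\,1.6,\,1.8]{BKW} made this uniform in a family $(V_a)$. They showed that $C$ can be taken independent of $a$, and that the $X_j$ can be taken to be the fibres of fixed schemes. Their statement excludes a proper subvariety of parameters $a$ and the primes dividing a polynomial $N\varphi(a)$, and it requires $g$ to be invertible on the total space. They also treat trace functions, under semiperversity and transversality assumptions, and they deduce bounds for the heights of the strata~\cite[Th.\,1.14,\,1.16]{BKW}. Other stratification theorems are due to Xu~\cite{Xu}, Bah and Shuddhodan~\cite{BS}, and Bonolis, Browning, Glas and Wang~\cite[App.\,A]{BBGW}. All of them concern finite fields.

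Much less is known modulo prime powers. The closest result of which we are aware is due to Lapkova and Xiao~\cite{LX}. It treats $q=p^2$ when $V$ is defined by a non-singular form, $f=0$ and $\chi=1$. There are strong uniform bounds for individual sums modulo $p^m$, see for instance \cite{CG,Ng}, but these do not stratify the frequencies. Aizenbud and Drinfeld~\cite{AD} locate the singularities of the $p$-adic Fourier transform of an algebraic measure, which is a qualitative counterpart of our problem.

We answer the following two questions.
\begin{enumerate}
\item Does one finite set of polynomials control the bad frequencies for \emph{all} moduli and all characters, with no loss as the exponents in $q$ grow?
\item Can this be done in a family with no excluded parameter and no excluded prime?
\end{enumerate}

\subsection{Stratification statements}

Let $W\subset\Aa^r_\Zz\times\Aa^n_\Zz$ be a locally closed subscheme, with coordinates $(a,x)$ and fibres $V_a$. It need not be reduced or flat. A family $\Delta\colon W\to\mathbf M\subset\Aa^r_\Zz$ as in \cite{BKW} takes this form on passing to the graph of $\Delta$. Given $f\colon W\to\Aa^1$ and $g\colon W\to\Gm$, let
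\[
S(a,h;q)=\sum_{x\in V_a(\Zz/q\Zz)}\chi(g(a,x))\psi(f(a,x)+h\cdot x).
\]
We view this as a function of $h\in\prod_{p\mid q}\Zz_p^n$, and we write $\mu$ for the Haar probability measure.

The strata depend on $\chi$ through one extra parameter. A \emph{slope} of $\chi$, with respect to $\psi$, is an integer $b$ such that
\[
\chi(\exp z)=\psi(bz)\qquad\text{for all } z\in\prod_{p\mid q}2p\Zz_p .
\]
A slope exists because the left side is an additive character of $z$; this is Postnikov's formula. If $\chi$ has squarefree conductor, one can take $b=0$.

\begin{definition}\label{def-strata}
A \emph{triangular system} $\sG$ consists of finite sets $\sG_i\subset\Zz[a,b,h_1,\dots,h_i]$, for $1\leq i\leq n$, each stable under all partial derivatives. We also write $\sG$ for their union.

Fix a prime $p$ and $(a,b)\in\Zz_p^{r+1}$. A point $h\in\Zz_p^n$ is \emph{regular} if $G(a,b,h)\neq0$ for every $G\in\sG$ such that $G(a,b,\cdot)$ is not the zero polynomial. Two regular points lie in the same \emph{stratum} if each $G\in\sG$ has the same valuation at both. The \emph{codimension} of $h$ is $\kappa_p(h)=\sum_i\kappa_{p,i}(h)$, where
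\[
\kappa_{p,i}(h)=\max\Bigl(0,\ \max_{\substack{G\in\sG_i\\ G(a,b,h)\neq0}}\bigl(v_p(G(a,b,h))-v_p(\partial_iG(a,b,h))\bigr)\Bigr),\qquad \partial_i=\frac{\partial}{\partial h_i}.
\]
For $(a,b)\in\Zz^{r+1}$, regular points and strata of $\prod_{p\mid q}\Zz_p^n$ are defined one prime at a time.
\end{definition}

Our main result is the following.

\begin{theorem}[Uniform stratification for all moduli]\label{th-main}
There are a triangular system $\sG$ and a constant $C$, depending only on $(W,f,g)$, with the following property. Let $q\geq1$ be any integer, $\psi$ a primitive additive character and $\chi$ a Dirichlet character modulo $q$, and $b$ a slope of $\chi$. Then, for every $a\in\Zz^r$,
\begin{equation}\label{eq-main}
|V_a(\Zz/q\Zz)|\leq\sum_{\Sigma}\mu(\Sigma)\max_{h\in\Sigma}|S(a,h;q)|^2\leq C^{\omega(q)}|V_a(\Zz/q\Zz)|,
\end{equation}
where $\Sigma$ runs over the strata. Moreover, for every regular $h$,
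\begin{equation}\label{eq-point}
|S(a,h;q)|^2\leq C^{\omega(q)}|V_a(\Zz/q\Zz)|\prod_{p\mid q}p^{\kappa_p(h)}.
\end{equation}
\end{theorem}

\begin{remark}
(1) The lower bound in \eqref{eq-main} follows from Parseval's identity and holds for any partition. So no other choice of strata can improve the upper bound, except for the value of $C$.

(2) A stratum of $\Zz_p^n$ of codimension $j$ has measure $\asymp p^{-j}$, and \eqref{eq-point} allows a loss $p^{j/2}$ on it. These are the exponents of Theorem~\ref{th-fk}. We get square-root cancellation whenever $h$ is regular and the numbers $\partial_iG/G$ are integral at the primes dividing $q$. The bound also covers a non-regular $h$, since $h$ may be replaced by any regular point congruent to it modulo $q$.

(3) Applying the theorem to a universal family shows that $C$, and the number and degrees of the polynomials defining the strata, depend only on $n$ and on the number and degrees of the polynomials defining $(V,f,g)$. The coefficients of the former are fixed polynomials in $b$ and in the coefficients of the latter.

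(4) The theorem becomes false if the valuations are truncated at the modulus, or if $\sG$ is not allowed to involve $b$. See Section~\ref{sec-examples}.

(5) We do not obtain explicit values for $C$ or for the degrees. We also treat only one character of arbitrary conductor. The next theorem allows in addition any number of characters of conductor $p$.
\end{remark}

As in \cite{FK,BKW}, the summand can include a trace function. An object $L$ of $D^b_c(X,\Ql)$, where $X$ is of finite type over $\Ff_p$ and $\ell\neq p$, is \emph{adapted} to a stratification if its cohomology sheaves are lisse on the strata. Its \emph{rank} is the largest total dimension of its stalks. It is \emph{tame} if the pullbacks of its cohomology sheaves to any smooth curve are tamely ramified at all points of the smooth compactification.

\begin{definition}
Fix a stratification $\sW$ of $W$ and an integer $\rho$. For $a\in\Ff_p^r$, a function $w$ on $V_a(\Ff_p)$ is \emph{admissible} if it is the trace function of a tame mixed object on $V_a$, of rank at most $\rho$, adapted to the stratification induced by $\sW$.
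\end{definition}

The object need only be given on the fibre. For example, $\chi_1\circ g_1$ is admissible for any character $\chi_1$ of $\Ff_p^\times$ and any invertible function $g_1$ on $V_a$. By Abhyankar's lemma, the objects of \cite[Th.\,1.14]{BKW} are tame outside a finite set of primes depending only on $\sW$.

\begin{theorem}[Uniform stratification for trace functions]\label{th-trace}
There are a triangular system $\sG$ and a constant $C$, depending only on $(W,f,g,\sW,\rho)$, with the following property. Let $q=p^m$ with $m\geq 1$, let $\psi,\chi,b$ be as in Theorem~\ref{th-main}, let $a\in\Zz_p^r$, and let $w$ be admissible for $\bar a$. Put
\[
S(h,\psi)=\sum_{x\in V_a(\Zz/q\Zz)}w(\bar x)\chi(g(a,x))\psi(f(a,x)+h\cdot x),\qquad
\|w\|^2=\sum_{x\in V_a(\Zz/q\Zz)}|w(\bar x)|^2 .
\]
\begin{enumerate}
\item We have $\sum_\Sigma\mu(\Sigma)\max_{h\in\Sigma}|S(h,\psi)|^2\leq C\|w\|^2$.
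\item If $h$ lies in the stratum $\Sigma$, then $C^{-1}\leq p^{\kappa_p(h)}\mu(\Sigma)\leq C$ and $|S(h,\psi)|^2\leq Cp^{\kappa_p(h)}\|w\|^2$.
\item If the conductor of $\chi$ divides $p$, then on each stratum $\Sigma$,
\[
\max_{h\in\Sigma}\max_{\psi'}|S(h,\psi')|^2\leq\frac{C}{\mu(\Sigma)}\int_\Sigma\Ee_{\psi'}|S(h,\psi')|^2\,dh,
\]
where $\psi'$ runs over the primitive additive characters modulo $q$.
\end{enumerate}
\end{theorem}

Theorem~\ref{th-main} follows from the case $w=1$ and the Chinese Remainder Theorem. For $m=1$ we obtain a statement of the classical kind, with nothing excluded.

\begin{theorem}[Prime moduli]\label{th-prime}
Given $(W,f,\sW,\rho)$, there are a constant $C$ and subsets $Y_1\supset\dots\supset Y_n$ of $\Aa^{r+n}_\Zz$ with the following properties.
\begin{enumerate}
\item Each $Y_j$ is a finite union of locally closed subschemes which are smooth over $\Aa^r_\Zz$ of relative dimension $n-j$.
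\item For every prime $p$, every $(a,h)\in\Ff_p^{r+n}$ outside $Y_j$, every admissible $w$ and every non-trivial $\psi$,
\[
\Bigl|\sum_{x\in V_a(\Ff_p)}w(x)\psi(f(a,x)+h\cdot x)\Bigr|\leq Cp^{(j-1)/2}\|w\|.
\]
\item For every $a\in\Zz^r$, the closure $X_{j,a}\subset\Aa^n_\Zz$ of the fibre of $Y_j$ has dimension at most $n-j$ modulo every prime. It is the zero set of integral polynomials of degree at most $C$, with coefficients bounded by $(2+|a|)^C$.
\end{enumerate}
\end{theorem}

\begin{remark}
For $w=\chi\circ g$ we have $\|w\|\ll p^{d/2}$ whenever $\dim V_{a,\Ff_p}\leq d$. In the language of \cite{BKW}, the triple $((X_{j,a}),1,C')$ is therefore a KL-datum for \emph{every} $a$ and \emph{every} invertible function on $V_a$, with $C'$ independent of both. If $w$ comes from a semiperverse object of weights $\leq0$ on the fibre, then $\|w\|\ll1$. Taking the closure of the part of $Y_j$ above $\mathbf M$, and discarding the parameters where the fibre dimension jumps, gives back \cite[Th.\,1.6,\,1.8,\,1.14]{BKW}, with a constant depending on the rank in the last case.
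\end{remark}

\subsection*{Notation}
We write $v=v_p$ and $|\cdot|_p$ for the valuation and absolute value of $\Cc_p$, and $\bar x$ for the reduction of $x$ modulo $p$. The symbol $\Ee$ denotes an average, and $\omega(q)$ is the number of prime divisors of $q$. A stratification of a scheme is a finite partition into reduced locally closed subschemes. We identify $\Ql$ with $\Cc$, and weights are integers. ``Bounded'' quantities, implied constants and the meaning of ``$p$ large'' depend only on the data fixed over $\Zz$ and on $\rho$.

\section{An application to short averages}\label{sec-application}

In this section $D\geq1$ is an upper bound for the sum of the degrees of the elements of a triangular system $\sG$.

\begin{lemma}\label{lm-roots}
Fix $p,a,b,h_1,\dots,h_{i-1}$ and $j\geq0$. The $h_i\in\Zz_p$ with $\kappa_{p,i}(h)\geq j$ lie in at most $D$ classes modulo $p^j$. Consequently, $\mu(\Sigma)\leq D^np^{-\kappa_p(h)}$ if $h$ lies in the stratum $\Sigma\subset\Zz_p^n$.
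\end{lemma}

\begin{proof}
We may assume $j\geq1$. For a non-zero polynomial $G$ in one variable, $G'(t)/G(t)$ is the sum of $(t-\alpha)^{-1}$ over its roots $\alpha$. If $|G'(t)/G(t)|_p\geq p^j$, then $|t-\alpha|_p\leq p^{-j}$ for some $\alpha$, and this determines $t$ modulo $p^j$. The second assertion follows by Fubini's theorem, since $\kappa_{p,i}$ is constant on strata and depends only on $h_1,\dots,h_i$.
\end{proof}

\begin{corollary}\label{cor-box}
There is a constant $C$, depending only on $(W,f,g)$, such that
\[
\sum_{h\in I_1\times\dots\times I_n}|S(a,h;q)|\leq C^{\omega(q)}|V_a(\Zz/q\Zz)|^{1/2}\prod_{i=1}^n\bigl(|I_i|+\sqrt q\bigr)
\]
for all $q$, $\chi$, primitive $\psi$ and $a\in\Zz^r$, and all intervals $I_1,\dots,I_n$ of integers.
\end{corollary}

\begin{proof}
Let $p^m$ exactly divide $q$. To each $h$ modulo $p^m$ we attach a regular lift $\tilde h\in\Zz_p^n$, one coordinate at a time, so that $\tilde h_i$ depends only on $h_1,\dots,h_i$. Regularity excludes finitely many values at each step. By Lemma~\ref{lm-roots}, the values with $p^{\kappa_{p,i}}>Dp^m$ form a set of measure less than $p^{-m}$, so we can avoid them too.

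For fixed $h_1,\dots,h_{i-1}$, the same lemma now gives
\[
\prod_{p\mid q}p^{\kappa_{p,i}(\tilde h)/2}\leq D^{\omega(q)/2}\sum_{d\mid q}d^{1/2}\,\mathbf 1_{h_i\in A_d},
\]
where $A_d$ is a union of at most $D^{\omega(q)}$ classes modulo $d$. The sum of the right side over $h_i\in I_i$ is at most
\[
D^{3\omega(q)/2}\sum_{d\mid q}d^{1/2}\Bigl(\frac{|I_i|}{d}+1\Bigr)\leq(4D^{3/2})^{\omega(q)}\bigl(|I_i|+\sqrt q\bigr).
\]
Apply \eqref{eq-point} at $\tilde h$, and sum over $h_n,\dots,h_1$ in this order.
\end{proof}

Parseval's identity alone gives square-root cancellation on average only for boxes with sides of size $q$. Every term in the expanded product is needed. Indeed, take $q$ odd, $V=\Aa^n$, $g=1$ and $f=\sum_{i\in J}x_i^2$. If the box contains $0$, the left side is at least $q^{n/2}\prod_{i\in J}|I_i|\prod_{i\notin J}\sqrt q$.

\section{Examples for explicit families}\label{sec-examples}

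Two features of Definition~\ref{def-strata} have no counterpart for prime moduli. Both are necessary.

\subsection{Linear congruences}

One might hope to define the strata by the integers $\gcd(G(a,h),q)$. This already fails for $q=p^2$. Take $W\colon a_1x_1+a_2x_2=0$, with $f=0$ and $g=1$. For $a=p(1,\alpha)$ and $h=sa$, we have $S(a,h;q)=|V_a(\Zz/q\Zz)|=p^3$.

Let $\sG\subset\Zz[a,h]$ be any finite set. Then $G(pa',ph')\equiv G(0)+p\,l_G(a',h')$ modulo $p^2$, where $l_G$ is the linear part of $G$. For $p$ large, we can choose $\alpha$ and $s$ so that no non-zero $l_G$ vanishes modulo $p$ at $(1,\alpha,s,s\alpha)$. At least half of the points of $p\Zz_p^2$ then give the same greatest common divisors as $h$. This set alone would contribute at least $p^4/2$ to \eqref{eq-main}, which is too large by a factor of order $p$.

\subsection{Twisted Kloosterman sums}

Take $V=\Gm$, $f=1/x$, $g=x$ and $q=p^3$ with $p>3$. Let $\chi$ have slope $b$ prime to $p$, and let $h=-b^2/4$. The derivative of the phase $1/x+hx+b\log x$ is $-(1-bx/2)^2/x^2$. Hence only the class of $2/b$ modulo $p$ contributes, and the summand is constant on it. This gives $|S|^2=p^4>p\,|V(\Zz/q\Zz)|$.

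If $\sG$ did not involve $b$, then for $p$ large we could choose $b$ so that all non-zero $G\in\sG$ are units at $h$. The stratum of $h$ would have measure at least $1/2$, contradicting \eqref{eq-main}.

\section{Uniformity in the modulus: general strategy}\label{sec-strategy}

The proofs in \cite{FK,BKW} rest on the semiperversity of a Fourier transform. The appendix of \cite{BKW} explains semiperversity as the geometric form of a mean-square bound, and Xu~\cite{Xu} bounds the dimensions of strata by means of moments. We also start from the mean square, which is known for every modulus. The task is to find strata on which a maximum is controlled by an average. Our basic tool is the following consequence of quasi-orthogonality. The coefficients in it are arbitrary, and this is why the exponent $m$ will cost nothing.

\begin{lemma}\label{lm-mean}
Let $c\geq1$, and let $U\subset\Aa^1_{\Ff_p}$ be the complement of at most $c$ geometric points. Consider at most $c$ mixed lisse sheaves on $U$, with ranks and Swan conductors at most $c$. Let $\phi$ be a complex linear combination of trace functions of their subquotients. If $p$ is large in terms of $c$, then
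\[
\max_{u\in U(\Ff_p)}|\phi(u)|\ll_c\frac1p\sum_{u\in U(\Ff_p)}|\phi(u)|.
\]
\end{lemma}

\begin{proof}
Each irreducible constituent is pure. It is either geometrically irreducible or induced from a proper extension of $\Ff_p$, and in the second case its trace function vanishes on $U(\Ff_p)$. Geometrically irreducible sheaves which are geometrically isomorphic have proportional trace functions. So $\phi=\sum_i\beta_it_i$, with at most $c^2$ terms, where the $t_i$ come from geometrically irreducible, geometrically distinct sheaves, normalized to have weight $0$.

Deligne's theorem~\cite{De} and the Euler--Poincar\'e formula give $\sum_ut_i(u)\overline{t_j(u)}=p\delta_{ij}+O_c(\sqrt p)$. Hence, for $p$ large,
\[
\max|\phi|^2\ll_c\sum_i|\beta_i|^2\leq\frac2p\sum_u|\phi(u)|^2\leq\frac2p\max|\phi|\sum_u|\phi(u)|.\qedhere
\]
\end{proof}

The proof of Theorem~\ref{th-trace} has four steps.
\begin{enumerate}
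\item[] \textbf{Step 1} (\emph{Representation}). We write counts of solutions of congruences as linear combinations of boundedly many tame trace functions. The exponent $m$ affects only the coefficients.
\item[] \textbf{Step 2} (\emph{Averaging}). We bound $|S(h,\psi)|^2$ by its average over $\psi$, which is such a count. A related comparison, which keeps the additive character of the residue field, is in \cite[Prop.\,4.1]{CGH}. The stationary set method~\cite{BGZZ} is a real analogue.
\item[] \textbf{Step 3} (\emph{Stratification}). We construct strata on which a non-negative count is bounded by its average, one variable at a time.
\item[] \textbf{Step 4} (\emph{Localization}). If $p^2$ divides the conductor of $\chi$, we show that only boundedly many small balls of values of $g$ contribute. On each of them, $\chi$ is an additive character of a polynomial of bounded degree.
\end{enumerate}

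\section{Stratification modulo prime powers, I}\label{sec-I}

This section carries out the first three steps. They prove Theorem~\ref{th-trace} when the conductor of $\chi$ divides $p$.

\subsection{Data}\label{ssec-data}

Let $y$ and $x$ be tuples of variables, the first $r$ entries of $y$ being $a$, and let $\tau$ be a tuple of integer parameters. We fix the following data:
\begin{itemize}
\item an integral linear combination $\theta(y,x;\tau)$ of characteristic functions of Boolean combinations of conditions
\begin{equation}\label{eq-cond}
v(P(y,x))\geq v(Q(y,x))+l(\tau),
\end{equation}
where $P,Q\in\Zz[y,x]$ and $l$ is affine-linear with integral coefficients;
\item a stratification of the affine space over $\Zz$ with coordinates $(a,x)$, and a bound for the rank.
\end{itemize}
Given $p$, $\tau$, $a\in\Zz_p^r$ and a function $w=t_L$ admissible for $\bar a$, we put
\[
\Phi(y)=\int\theta(y,x;\tau)\,w(\bar x)\,dx,
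\]
where the entries of $x$ and $y$ lie in $\Zz_p$. We call $\Phi$ a \emph{volume function}. All statements about $\Phi$ are uniform in $p$, $\tau$, $y$ and $w$. Let $O_e$ be the ring of integers of the unramified extension of $\Qq_p$ of degree $e$. The same integral over $O_e$, with the trace function of $L$ over $\Ff_{p^e}$, defines a function $\Phi_e$.

The condition that $(a,x)$ reduces to a point of $W(\Zz/p^m\Zz)$ is a Boolean combination of conditions \eqref{eq-cond}, with $m$ among the $\tau$. So are polynomial congruences involving $f$ and $g^{\pm1}$, even with fixed rational coefficients. Indeed, $W$ is covered by finitely many open sets on which $f$ and $g^{\pm1}$ are quotients of polynomials with invertible denominators. We extend $\sW$ to a stratification of $\Aa^{r+n}_\Zz$, and we extend $w$ by zero.

If $w$ is admissible, then so is its complex conjugate. To see this, take the graded pieces of the weight filtrations of the cohomology sheaves on the strata~\cite[3.4.1]{De}, and replace a piece $\sF$ of weight $i$ by $\sF^\vee(-i)$. Hence $w(x)\overline{w(x')}$ is admissible for the product stratification over $\Aa^r$, with rank bound $\rho^2$.

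\subsection{Representation}

We need a variant, for tame objects given only on a fibre, of the uniformity theorems of \cite[\S\,3]{KL} and \cite[Th.\,2.1]{FK}. The proof follows their method.

\begin{lemma}\label{lm-tame}
Let $\pi\colon X\to T$ be a morphism of separated schemes of finite type over $\Aa^r_\Zz$, and fix a stratification of $X$. There is a stratification of $T$ such that, for $p$ large, $\bar a\in\Ff_p^r$, and $L$ tame and adapted of rank at most $\rho$ on $X_{\bar a}$, the object $R\pi_!L$ is tame and adapted of rank $O(\rho)$ on $T_{\bar a}$.
\end{lemma}

\begin{proof}
Call a morphism \emph{good} if its source is the complement of a relative divisor with strict normal crossings in a scheme which is smooth and proper over its target. By excision and noetherian induction, we may replace $X$ by a non-empty reduced open subscheme, and assume that $L$ is a lisse sheaf. We may then replace $T$ and $\Aa^r_\Zz$ by subschemes through which $X$ maps. Components lying over a single prime can be ignored. Resolution of singularities over the generic points, followed by spreading out, reduces us to morphisms $X\to T\to B$ where $B$ is smooth over $\Zz$ and $X\to T$, $T\to B$ and $X\to B$ are good.

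Lift $\bar a$ to $a\in B(\Zz_p)$. For a lisse sheaf on a good scheme over $\Ff_p$, tameness on curves is equivalent to tameness along the boundary~\cite{KS}. By the specialization theorem for tame coverings~\cite[XIII]{SGA1}, $L$ extends to a lisse sheaf $\tilde L$ on the $\Zz_p$-scheme $X_a$. By Abhyankar's lemma, $\tilde L$ is tame along the boundary of $X_a\to T_a$. So the sheaves $R^i\pi_!\tilde L$ are lisse on $T_a$ \cite[Th.\,finitude, App.]{SGA45}. By Abhyankar's lemma again, their restrictions to $T_{\bar a}$ are tame.

Their ranks can be computed at complex points of $T$. There they are at most $\rho$ times the number of cells in a triangulation of the compactified fibre, compatible with the boundary. These fibres have finitely many topological types.
\end{proof}

For $z\in O_e$ non-zero, let $\ac(z)$ be the reduction of $p^{-v(z)}z$, and put $\ac(0)=0$. For $\nu\in(\Zz\cup\{\infty\})^s$, let $\lambda^\nu\xi=(\lambda^{\nu_j}\xi_j)_{j\leq s}$, where the entries with $\nu_j=\infty$ are $0$.

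\begin{proposition}\label{pr-rep}
Let $\Phi$ be a volume function. There are an integer $N\geq1$, a tuple $G=(G_1,\dots,G_s)$ in $\Zz[y]$ and a finite set $\sP\subset\Zz[a,\xi_1,\dots,\xi_s]$ such that the following hold for any given $p,\tau,a,L$.
\begin{enumerate}
\item If $G_j(y')\in G_j(y)(1+Np\Zz_p)$ for all $j$, then $\Phi(y')=\Phi(y)$.
\item If $p$ is large, there are boundedly many tame mixed objects $R_i$ on $\Aa^s_{\Ff_p}$, of bounded rank, adapted to the stratification by the vanishing or non-vanishing of the $P(\bar a,\cdot)$, $P\in\sP$. For each $\nu$, there are $\gamma_i\in\Qq(T)$, with no pole in $(1,\infty)$, such that
\begin{equation}\label{eq-rep}
\Phi_e(y)=\sum_i\gamma_i(p^e)\,t_{R_i}(\lambda^\nu\ac G(y);\Ff_{p^e})
\end{equation}
for all $e\geq1$, all $\lambda\in\Ff_{p^e}^\times$, and all $y$ over $O_e$ which extend $a$ and satisfy $v(G(y))=\nu$.
\end{enumerate}
\end{proposition}

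\begin{proof}
We use three known results. In the first two, the field runs over the finite extensions of all $\Qq_p$, with an arbitrary choice of uniformizer to define the angular components. We write $\mathfrak m$ for the maximal ideal and $T$ for the size of the residue field. ``Definable'' refers to the Denef--Pas language without parameters. For large $p$, results (a) and (b) are due to Cluckers and Loeser~\cite{CL1,CL2} and Pas~\cite{Pas}. For a fixed field see~\cite{Den}, and for all $p$ together see~\cite{CH}.
\begin{enumerate}
\item[(a)] The volume of a definable family of sets of integral points is a motivic constructible function of the parameters. That is, it is a fixed polynomial, with coefficients in $\Zz[T^{\pm1},(1-T^{-i})^{-1}:i\geq1]$, in functions of three kinds: definable integer-valued functions $\alpha$, their exponentials $T^\alpha$, and cardinalities of definable families of sets of tuples modulo $N\mathfrak m$, for a fixed integer $N$.
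\item[(b)] Every formula is equivalent to one in which the field variables $y$ occur only through the valuations, and the angular components modulo $N\mathfrak m$, of finitely many $G_j\in\Zz[y]$. For $p$ large, it is a Boolean combination of ring formulas in the $\ac G_j(y)$ and the residue variables, and of Presburger formulas in the $v(G_j(y))$ and the integer variables.
\item[(c)] In large finite fields, every ring formula $\vartheta(\xi)$ is equivalent to a fixed Boolean combination of formulas $\exists z\ P(\xi,z)=0$, with $z$ a single variable and $P$ an integral polynomial (Kiefe~\cite{Ki}).
\end{enumerate}

Let $\Phi(y,\zeta)$ be the integral of $\theta$ over the $x$ which reduce to $\zeta$. Then $\Phi_e(y)=\sum_\zeta t_L(\zeta)\Phi(y,\zeta)$. Applying (a) and (b) to $\Phi(y,\zeta)$ proves (1).

Now let $p$ be large, and split into cases according to the truth values of the formulas in (b). In each case, the functions $\alpha$ depend only on $(\nu,\tau)$. The cardinalities count the solutions of ring formulas with parameters $(\ac G(y),\zeta)$.

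Consider the rational linear combinations of functions which count points in the fibres of a morphism of affine schemes of finite type over $\Zz$. They are stable under products and under summation over a variable, and they include the characteristic functions of constructible sets. If a non-zero polynomial of degree at most $\delta$ has $J$ roots, then $\mathbf 1_{J>0}=\sum_{1\leq j\leq\delta}(-1)^{j-1}\binom Jj$. So by (c), they include all the counts above. Thus there are fixed affine schemes $Z_i$ over the space of $(\xi,\zeta)$ such that
\[
\Phi(y,\zeta)=\sum_i\gamma_i(p^e)\,|Z_{i,(\ac G(y),\zeta)}(\Ff_{p^e})|,
\]
where the $\gamma_i$ depend only on $(\nu,\tau)$.

Let $R_i=R(\pr_\xi)_!\pr_\zeta^*L$, for the two projections from $Z_i$. It is mixed by \cite{De}. Lemma~\ref{lm-tame}, applied to $\Aa^r\times Z_i\to\Aa^r\times\Aa^s$, gives $\sP$ and the other properties of $R_i$. The trace formula gives \eqref{eq-rep} for $\lambda=1$.

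Finally, $\Phi_e$ does not depend on the uniformizer. Replacing the uniformizer $p$ by $p/\tilde\lambda$, where $\tilde\lambda$ lifts $\lambda$, multiplies $\ac(z)$ by $\lambda^{v(z)}$. This gives \eqref{eq-rep} for every $\lambda$.
\end{proof}

\subsection{Averaging}

\begin{proposition}\label{pr-average}
Let $\Phi(y,t)$ be a volume function, where $t$ is one variable. Suppose that, for given $p,\tau,y,w$, it is periodic in $t$ modulo $q=p^m$, with $m\geq1$. Put $\widehat\Phi(\psi)=\sum_{t\bmod q}\Phi(y,t)\psi(t)$. Then
\[
\max_\psi|\widehat\Phi(\psi)|^2\ll\Ee_\psi|\widehat\Phi(\psi)|^2,
\]
where $\psi$ runs over the primitive additive characters modulo $q$.
\end{proposition}

\begin{proof}
Fix $\psi$. The primitive characters are $\psi_\eta(t)=\psi(\eta t)$ with $\eta\in(\Zz/q\Zz)^\times$, and
\[
\widehat\Phi(\psi_\eta)=\sum_{0\leq t_0<p^{m-1}}\psi(\eta t_0)A_{t_0}(\eta),\qquad
A_{t_0}(\eta)=\sum_{u\bmod p}\Phi(y,t_0+p^{m-1}u)\psi(p^{m-1}\eta u).
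\]
Here $A_{t_0}(\eta)$ depends only on $\eta$ modulo $p$. Averaging first over each class modulo $p$ gives
\[
\Ee_\eta|\widehat\Phi(\psi_\eta)|^2=\sum_{t_0}\Ee_{\eta\in\Ff_p^\times}|A_{t_0}(\eta)|^2 .
\]
Suppose that $|t_0-\alpha|_p>p^{1-m}/|N|_p$ for all roots $\alpha$ of the non-zero polynomials $G_j(y,\cdot)$. Then $\Phi$ is constant on $t_0+p^{m-1}\Zz_p$ by Proposition~\ref{pr-rep}(1), and $A_{t_0}=0$. This leaves boundedly many $t_0$. By the Cauchy--Schwarz inequality, it suffices to show that $\max|A_{t_0}|\ll\Ee|A_{t_0}|$ on $\Ff_p^\times$. This is trivial for bounded $p$, so let $p$ be large.

Write each non-zero $G_j(y,t_0+p^{m-1}u)$ as $p^{\nu_j}$ times a primitive polynomial in $u$, with reduction $\xi_j(u)$. Put $\xi_j=0$ for the other indices. Let $U\subset\Aa^1_{\Ff_p}$ be the complement of the zeros of those $\xi_j(u)$ and $P(\bar a,\xi(u))$ which are not identically zero. By \eqref{eq-rep}, the function $u\mapsto\Phi(y,t_0+p^{m-1}u)$ on $\Ff_p$ is a linear combination of boundedly many functions. Each is either a delta function, or the trace function of a tame mixed lisse sheaf of bounded rank on $U$, extended by zero.

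In both cases the Fourier transform is, up to sign, the trace function of a mixed lisse sheaf on $\Gm$. This sheaf has bounded rank, is tame at $0$, and has slopes at most $1$ at $\infty$ \cite[\S\S\,2.3--2.4]{La}. So Lemma~\ref{lm-mean} applies to $A_{t_0}$.
\end{proof}

\subsection{Stratification}

The equations $P(\bar a,\ac G(y))=0$, along which the $R_i$ may fail to be lisse, need not be expressible through valuations of polynomials. The freedom to vary $\lambda$ in \eqref{eq-rep} will show that only their weighted homogeneous parts matter, and those can be so expressed.

\begin{lemma}\label{lm-one}
Let $\Phi(y,t)$ be a volume function, where $t$ is one variable. There is a finite set $\sH_0\subset\Zz[y,t]$ such that the following holds for every finite set $\sH\supset\sH_0$ stable under $\partial_t$.

Suppose that $H(y,t)\neq0$ for each $H\in\sH$ with $H(y,\cdot)\neq0$. Let $\kappa$ be the maximum of $0$ and of the numbers $v(H(y,t))-v(\partial_tH(y,t))$ for these $H$. Then
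\[
|\Phi(y,t)|\ll_{\sH}p^\kappa\int_E|\Phi(y,t')|\,dt',
\]
where $E$ is the set of $t'\in\Zz_p$ such that $v(H(y,t'))=v(H(y,t))$ for all $H\in\sH$.
\end{lemma}

\begin{proof}
Take $N$, $G$ and $\sP$ from Proposition~\ref{pr-rep}. View each $P\in\sP$ as a polynomial in $\xi$ with coefficients in $\Zz[a]$. Let $\sH_0$ consist of the $G_j$ and of all $P'(a,G_1,\dots,G_s)$, where $P'$ is the sum of some of the terms of some $P\in\sP$. Let $D$ bound the degrees in $\sH$.

If $H\in\sH$ and $H(y,\cdot)\neq0$, then $v(\partial_t^jH(y,t))\geq v(H(y,t))-j\kappa$ for all $j$. Therefore
\begin{equation}\label{eq-flat}
H(y,t+p^\kappa u)=H(y,t)H^\flat(u),\qquad H^\flat\in1+\sum_{1\leq j\leq D}\Zz_p\frac{u^j}{j!}.
\end{equation}
It follows that the ball $t+p^{\kappa+1}ND!\,\Zz_p$ lies in $E$, and that $\Phi(y,\cdot)$ is constant on it. This proves the lemma for bounded $p$.

Let $p$ be large, so that $H^\flat\in1+u\Zz_p[u]$. Let $U\subset\Aa^1_{\Ff_p}$ be the complement of the zeros of the reductions of the $H^\flat$. It contains $0$. Put $\nu=v(G(y,t))$. If $u\in O_e$ reduces into $U$, then $G(y,t+p^\kappa u)$ has valuation $\nu$ and angular component $\xi(\bar u)$, where $\xi\colon U\to\Aa^s$ is a polynomial map of bounded degree. So $\Phi_e(y,t+p^\kappa u)$ is a function $\phi_e(\bar u)$, and
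\begin{equation}\label{eq-phi}
\phi_e(u)=\sum_i\gamma_i(p^e)\,t_{R_i}(\lambda^\nu\xi(u);\Ff_{p^e})\qquad\text{for all }(\lambda,u)\in(\Gm\times U)(\Ff_{p^e}).
\end{equation}

Let $U'\subset U$ be the complement of the zeros of those $P(\bar a,\xi(u))$ which are not identically zero. It omits boundedly many points, and the $\xi^*R_i$ are lisse on it. Define $\Omega\subset\Gm\times U$ in the same way from the functions $P(\bar a,\lambda^\nu\xi(u))$. The pullbacks of the $R_i$ by $(\lambda,u)\mapsto\lambda^\nu\xi(u)$ are lisse on $\Omega$. The difficulty is that $U'$ may not contain $0$.

\medskip
\textbf{Claim 1.} \emph{The open set $\Omega$ meets $\Gm\times\{0\}$.}
\medskip

Discard the terms of $P$ which involve a variable $\xi_j$ with $\nu_j=\infty$. Let $P_d$ be the sum of the remaining terms of weight $d$, where $\xi_j$ has weight $\nu_j$. Then
\[
P(\bar a,\lambda^\nu\xi(u))=\sum_d\lambda^dP_d(\bar a,\xi(u)).
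\]
The polynomial $H=P_d(a,G)$ lies in $\sH_0$, and $P_d(\bar a,\xi(u))$ is the reduction of $p^{-d}H(y,t+p^\kappa u)$. By \eqref{eq-flat}, this reduction vanishes identically if it vanishes at $u=0$. Hence $P(\bar a,\lambda^\nu\xi(u))$ vanishes identically if it vanishes on $\Gm\times\{0\}$. This proves Claim 1.

\medskip
\textbf{Claim 2.} \emph{On $U''=U'\cup\{0\}$, the function $\phi_1$ is a linear combination of the trace functions of boundedly many tame mixed lisse sheaves of bounded rank.}
\medskip

Choose $\gamma\in\Zz[T]$ with $\gamma(p)\neq0$ and $\gamma\gamma_i\in\Zz[T]$ for all $i$. A Tate twist multiplies traces over $\Ff_{p^e}$ by a power of $p^e$. So by \eqref{eq-phi} with $\lambda=1$, the functions $\gamma(p^e)\phi_e$ on $U'$ are the trace functions of a virtual sheaf $\sum_jn_j[\sF_j]$. Here the $n_j$ are non-zero integers, and the $\sF_j$ are distinct irreducible lisse sheaves on $U'$. Each is a Tate twist of a constituent of a cohomology sheaf of some $\xi^*R_i$. In the same way, the functions $(\lambda,u)\mapsto\gamma(p^e)\phi_e(u)$ on $\Omega$ are the trace functions of $\sum_jn'_j[\sE_j]$, with $n_j'\neq0$ and with distinct irreducible lisse sheaves $\sE_j$ on $\Omega$.

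Let $\Omega'=\Omega\cap(\Gm\times U')$, and let $\pr(\lambda,u)=u$. The group $\pi_1(\Omega')$ maps onto both $\pi_1(\Omega)$ and $\pi_1(U')$. So the $\sE_j$ remain irreducible and distinct on $\Omega'$, and so do the $\pr^*\sF_j$. By Chebotarev's theorem, we can renumber so that $n_j=n'_j$ and $\sE_j\simeq\pr^*\sF_j$ on $\Omega'$.

By Claim 1, there is a geometric point $(\lambda,0)$ of $\Omega$. Restricting to $\{\lambda\}\times U$ shows that $\sF_j$ is unramified at $0$. It therefore extends to a lisse sheaf on $U''$, and the isomorphism extends to $\Omega\cap(\Gm\times U'')$. This extension is mixed, since the $\sE_j$ are. For all large $e$, there is $\lambda\in\Ff_{p^e}^\times$ with $(\lambda,0)\in\Omega$, and evaluating at this point gives
\[
\gamma(p^e)\phi_e(0)=\sum_jn_j\,t_{\sF_j}(0;\Ff_{p^e}).
\]
Both sides are fixed linear combinations of $e$-th powers of non-zero numbers, the left side by \eqref{eq-phi} with $\lambda=1$. So the identity also holds for $e=1$. Up to Tate twists there are boundedly many $\sF_j$, and Claim 2 follows.

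Lemma~\ref{lm-mean} now gives $|\phi_1(0)|\ll p^{-1}\sum_{u\in U''(\Ff_p)}|\phi_1(u)|$. Each $u\in U''(\Ff_p)$ corresponds to a ball of measure $p^{-\kappa-1}$ contained in $E$, so the lemma follows.
\end{proof}

\begin{proposition}\label{pr-strat}
Given finitely many volume functions $\Phi(a,b,h)$, there is a triangular system with the following property. Suppose that one of them, for given $p,\tau,a,b,w$, is non-negative for all $h\in\Zz_p^n$. Then, for every stratum $\Sigma$ and every $h\in\Sigma$,
\[
\Phi(a,b,h)\ll p^{\kappa_p(h)}\int_\Sigma\Phi(a,b,h')\,dh'.
\]
\end{proposition}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Put $y=(a,b,h_1,\dots,h_{n-1})$. Let $\sG_n$ consist of the elements of the sets $\sH_0$ of Lemma~\ref{lm-one}, for $t=h_n$ and all the given $\Phi$, together with all their partial derivatives. For each $\Phi$ and each subset $\sH'\subset\sG_n$, put
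\[
\Phi'(y)=\int_{\Zz_p}\Phi(y,t)\prod_{H\in\sH'}\mathbf 1_{v(H(y,t))=\nu_H}\,dt.
\]
This is a volume function, with the $\nu_H$ as new integer parameters. Let $\sG_1,\dots,\sG_{n-1}$ be given by the induction hypothesis for these finitely many functions.

Let $h\in\Sigma$. Take for $\sH'$ the set of $H\in\sG_n$ with $H(a,b,\cdot)\neq0$, and put $\nu_H=v(H(a,b,h))$. Lemma~\ref{lm-one} gives $\Phi(y,h_n)\ll p^{\kappa_{p,n}(h)}\Phi'(y)$. The function $\Phi'$ is non-negative, and its integral over the stratum of $(h_1,\dots,h_{n-1})$ equals $\int_\Sigma\Phi$. The induction hypothesis completes the proof.
\end{proof}

\subsection{Conclusion}\label{ssec-conclusion}

Call a function $M\geq0$ on $\Zz_p^n$ a \emph{majorant} if
\begin{equation}\label{eq-majorant}
|S(h,\psi)|^2\ll M(h),\qquad \int_{\Zz_p^n}M(h)\,dh=\|w\|^2,
\end{equation}
and if $M$ is a volume function of $(a,b,h)$, up to a positive factor independent of $h$. We will construct one majorant for all $\chi$ of conductor dividing $p$, and a second one for all other $\chi$.

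Let $\sG$ be given by Proposition~\ref{pr-strat} for these two volume functions and the constant function $1$. The constant function, together with Lemma~\ref{lm-roots}, gives $p^{\kappa_p(h)}\mu(\Sigma)\asymp1$ for $h\in\Sigma$. Hence
\begin{equation}\label{eq-final}
\mu(\Sigma)\max_{h\in\Sigma}|S(h,\psi)|^2\ll\int_\Sigma M(h)\,dh .
\end{equation}
Parts (1) and (2) of Theorem~\ref{th-trace} follow from \eqref{eq-majorant} and \eqref{eq-final}.

Suppose that the conductor of $\chi$ divides $p$. Then $w\cdot(\chi\circ g)$ is admissible, so we may assume that $\chi=1$. Write $F(x)=f(a,x)+h\cdot x$, and take
\[
M(h)=\Ee_{\psi'}|S(h,\psi')|^2 .
\]
The integral of $w(\bar x)$ over the $x$ which reduce into $V_a(\Zz/q\Zz)$ and satisfy $F(x)\equiv t\bmod q$ is a volume function of $(a,h,t)$. Proposition~\ref{pr-average} applied to it gives the first part of \eqref{eq-majorant}, for every primitive $\psi$. The second part is Parseval's identity. Finally, the formula for Ramanujan sums gives
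\begin{equation}\label{eq-raman}
M(h)=\frac{p}{p-1}\sum_{x,x'\in V_a(\Zz/q\Zz)}w(\bar x)\overline{w(\bar x')}\Bigl(\mathbf 1_{p^m\mid F(x)-F(x')}-\frac1p\mathbf 1_{p^{m-1}\mid F(x)-F(x')}\Bigr).
\end{equation}
The factor $1/p$ is the integral of $\mathbf 1_{v(z)\geq1}$ over an extra variable $z$. So $(1-1/p)q^{-2n}M$ is a volume function, and $M$ is a majorant. With this choice, \eqref{eq-final} also proves part (3).

\section{Stratification modulo prime powers, II}\label{sec-II}

It remains to construct a majorant when $\chi$ has conductor $p^c$ with $2\leq c\leq m$. The definition of a slope gives $v(b)\geq m-c$, with equality if $c\geq2+v(2)$.

\subsection{Localization}

We use the following theorem of Dwork--Robba and Dwork--van der Poorten~\cite{DR,DP}, in the form given in \cite[Th.\,4.4]{BB}. Let $Q\in\Cc_p[u,t]$ have degree at most $D$ in $t$, and suppose that the resultant in $t$ of $Q$ and $\partial_tQ$ has no zero in the disc $|u-u_0|_p<R$. Then the roots of $Q$, expanded as power series at $u_0$, converge in this disc if $p>D$. In all cases they converge for $|u-u_0|_p<R/(Dp)$.

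We also use the standard consequence of Newton polygons that
\begin{equation}\label{eq-newton}
|H_j|_p\leq|H_0|_pR^{-j}\quad\text{if $\textstyle\sum_jH_jz^j$ converges and has no zero for $|z|_p<R$.}
\end{equation}

\begin{proposition}\label{pr-local}
Let $\Phi(y,u,t)$ be a volume function, where $u$ and $t$ are single variables. There is an integer $K\geq1$ with the following property. For every $p$ and $c\geq2$, there is an integer $k$ with $1+v(2)\leq k\leq c\leq Kk$ such that, for all $m,\psi,\chi$ as above and all $\tau,y,w$, the integral
\[
\int_B\int_{\Zz_p}\Phi(y,u,t)\chi(u)\psi(t)\,dt\,du
\]
vanishes for all but at most $K$ cosets $B$ of $1+p^k\Zz_p$ in $\Zz_p^\times$.
\end{proposition}

\begin{proof}
If $p^c$ is bounded, we take $k=c$. So we may assume that $v(b)=m-c$, and in particular $b\neq0$. Let $k\geq1+v(2)$, to be chosen at the end. The positive integers $N_1,N_2,\dots$ below depend only on the data defining $\Phi$.

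\emph{The exceptional cosets.} Take $N$ and the $G_j$ from Proposition~\ref{pr-rep}. Specialize $y$, and discard the $G_j$ which become zero. Let $Q\in\Qq_p[u,t]$ be the squarefree part of $t\prod_jG_j$. Its degree is at most a fixed $D$. Let $\alpha_i(u)$ be its roots in $t$, and let $\alpha_I$ be the mean of the $\alpha_i$ over a non-empty set $I$ of indices.

The algebraic function $\alpha_I'(u)+b/u$ is non-zero, since the logarithm is not algebraic. It satisfies an irreducible equation of bounded degree over $\Qq_p[u]$. The constant term of this equation is a non-zero polynomial in $u$, of bounded degree, which vanishes at the zeros of every branch. Let $Z\subset\Cc_p$ consist of $0$, the zeros of these constant terms, and the zeros of the resultant of $Q$ and $\partial_tQ$. This set has bounded size. It contains the zeros of the leading coefficients in $t$ of the $G_j$.

Put $N_1=2N(D!)^2$, $\varepsilon=|N_1|_p/p$ and $R=p^{-k}/\varepsilon$. Choose $N_2$ with $|N_2|_p\leq1/(Dp)$ for all $p\leq D$. We discard the cosets $B=u_0+p^k\Zz_p$ for which the disc $|u-u_0|_p<R/|N_2|_p$ meets $Z$. There are at most $|Z|N_1N_2$ of them.

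Fix any other coset $B$. Then $R\leq1$, since $0\in Z$, and the $\alpha_i$ are analytic for $|u-u_0|_p<R$. By \eqref{eq-newton},
\begin{equation}\label{eq-small}
|H(u)-H(u_0)|_p\leq\varepsilon|H(u_0)|_p\qquad(u\in B)
\end{equation}
whenever $H$ is a difference $\alpha_i-\alpha_j$ or the leading coefficient of some $G_j$.

\emph{The inner integral.} We identify the fibres over $B$ by an isometry, of the kind used by Halupczok~\cite{Ha}. For $t\in\Zz_p$, let $I(t)$ be the set of $i$ for which $|t-\alpha_i(u_0)|_p$ is minimal. For $u\in B$, put
\[
\delta_I(u)=\alpha_I(u)-\alpha_I(u_0),\qquad \sigma_u(t)=t+\delta_{I(t)}(u).
\]
The set $I(t)$ is stable under the Galois group of $\Qq_p$, so the series $\delta_{I(t)}$ has coefficients in $\Qq_p$.

For any $j$, the difference between $\sigma_u(t)-\alpha_j(u)$ and $t-\alpha_j(u_0)$ is the mean over $i\in I(t)$ of
\begin{equation}\label{eq-diff}
(\alpha_i-\alpha_j)(u)-(\alpha_i-\alpha_j)(u_0).
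\end{equation}
For these $i$ we have $|(\alpha_i-\alpha_j)(u_0)|_p\leq|t-\alpha_j(u_0)|_p$. By \eqref{eq-small}, the difference has absolute value at most $\varepsilon|D!|_p^{-1}|t-\alpha_j(u_0)|_p$. Since $0$ is one of the roots, $\sigma_u$ maps $\Zz_p$ to itself. Factoring each $G_j$ into linear factors, and using $\varepsilon|D!|_p^{-1}<|N|_p$, we also obtain
\[
G_j(u,\sigma_u(t))\in G_j(u_0,t)(1+Np\Zz_p).
\]
Hence $\Phi(y,u,\sigma_u(t))=\Phi(y,u_0,t)$.

The map $\sigma_u$ preserves the distance between $t$ and $t'$. This is clear if $I(t)=I(t')$. Otherwise, $|t-t'|_p$ is at least the distance from either point to its nearest root. So $|(\alpha_i-\alpha_j)(u_0)|_p\leq|t-t'|_p$ for $i\in I(t)$ and $j\in I(t')$. Averaging \eqref{eq-diff} over these pairs gives
\[
|\delta_{I(t)}(u)-\delta_{I(t')}(u)|_p\leq\varepsilon|D!|_p^{-2}|t-t'|_p<|t-t'|_p,
\]
as required.

An isometry of $\Zz_p$ into itself is a measure-preserving bijection. Changing variables by $\sigma_u$, we find
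\[
\int_{\Zz_p}\Phi(y,u,t)\psi(t)\,dt=\sum_IA_I\,\psi(\delta_I(u))\qquad(u\in B),
\]
where $I$ runs over the sets $I(t)$ and the $A_I$ do not depend on $u$.

\emph{The outer integral.} Fix such a set $I$, put $u=u_0(1+z)$, and write
\[
\Theta(z)=\delta_I(u)+b\log(1+z)=\sum_{j\geq1}\Theta_jz^j .
\]
It suffices to show that the integral of $\psi(\Theta(z))$ over $p^k\Zz_p$ vanishes. By the choice of $Z$, the derivative $\Theta'$ has no zero for $|z|_p<R$. So \eqref{eq-newton} gives
\begin{equation}\label{eq-theta}
|j\Theta_j|_p\leq|\Theta_1|_pR^{1-j}.
\end{equation}
Since $\varepsilon\leq|2|_p/p$, we have $\varepsilon^{j-1}<|j|_p$ for $j\geq2$. It follows that $\Theta/\Theta_1$ is an isometry of $p^k\Zz_p$. The integral therefore vanishes as soon as $v(\Theta_1)+k<m$.

To bound $v(\Theta_1)$, we use the transcendence of the logarithm once more. The series $-\delta_I/b=\log(1+z)-\Theta/b$ is a root of a primitive polynomial $P\in\Zz_p[z,T]$ whose degree is at most a fixed $D'$. There is an integer $K_0\geq1$ such that the linear map
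\[
P\longmapsto P(z,\log(1+z))\bmod z^{K_0}
\]
is injective on rational polynomials of degree at most $D'$. This map has a left inverse with rational coefficients. So, for our $P$, some coefficient of $P(z,\log(1+z))$ of order less than $K_0$ has absolute value at least $|N_3|_p$.

Let $\eta=\max_{j<K_0}|\Theta_j/b|_p$. Modulo $z^{K_0}$, the denominators of $\log(1+z)$ divide $K_0!$. If $\eta\leq1$, the coefficients of order less than $K_0$ of
\[
P(z,\log(1+z))=P(z,\log(1+z))-P(z,\log(1+z)-\Theta/b)
\]
thus have absolute value at most $\eta|K_0!|_p^{-D'}$. Hence in all cases $\eta\geq|N_4|_p$, with $N_4=N_3(K_0!)^{D'}$. By \eqref{eq-theta}, and since $p^{1-k}\leq R\leq1$, we obtain
\[
v(\Theta_1)\leq m-c+(k-1)K_0+v(N_5),\qquad N_5=N_4K_0!.
\]
So the integral vanishes provided that
\[
(k-1)(K_0+1)\leq c-2-v(N_5).
\]
We take for $k$ the largest integer satisfying this inequality. If $k\geq1+v(2)$, then $k\leq c\ll k$, as required. Otherwise $p$ divides $2N_5$ and $c$ is bounded, which is the case treated at the start.
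\end{proof}

\subsection{Conclusion}

Write $g(x)$ for $g(a,x)$, and let $F(x)=f(a,x)+h\cdot x$ as before. Let $\Phi(a,h,u,t)$ be the integral of $w(\bar x)$ over the $x$ which reduce into $V_a(\Zz/q\Zz)$ and satisfy $g(x)\equiv u$ and $F(x)\equiv t$ modulo $q$. Apply Proposition~\ref{pr-local} to this volume function, and note that $k$ does not depend on $h$.

Let $S_B(h)$ be the part of $S(h,\psi)$ where $g(x)\in B$. It is $q^{n+2}$ times the integral in the proposition. So at most $K$ of these parts are non-zero, and
\[
|S(h,\psi)|^2\leq K\sum_B|S_B(h)|^2 .
\]

Put $\Lambda(u)=-\sum_{1\leq j\leq2K}(1-u)^j/j$. For $z\in p^k\Zz_p$ and $j>2K$, we have $v(z^j/j)\geq jk/2\geq c$. Hence
\begin{equation}\label{eq-log}
b\log u\equiv b\Lambda(u)\bmod q\qquad\text{for }u\in1+p^k\Zz_p .
\end{equation}
Choose $u_B\in B$. For a primitive additive character $\psi'$, put
\[
F_B(x)=F(x)+b\Lambda(u_B^{-1}g(x)),\qquad
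T_B(h,\psi')=\sum_{\substack{x\in V_a(\Zz/q\Zz)\\ g(x)\in B}}w(\bar x)\psi'(F_B(x)).
\]
Then $S_B(h)=\chi(u_B)T_B(h,\psi)$. We claim that
\[
M(h)=\sum_B\Ee_{\psi'}|T_B(h,\psi')|^2
\]
is a majorant.

The weighted volume of the $x$ in this sum with $F_B(x)\equiv t\bmod q$ is a volume function of $(a,b,h,u_B^{-1},t)$, with integer parameters $(m,k)$. Proposition~\ref{pr-average} gives $|S_B(h)|^2\ll\Ee_{\psi'}|T_B(h,\psi')|^2$, uniformly in $B$. This proves the first part of \eqref{eq-majorant}. The second part is Parseval's identity, applied for each $B$ and $\psi'$.

Finally, expand the squares as in \eqref{eq-raman}. After summing over $B$, the pairs $(x,x')$ which occur are those with $g(x)\equiv g(x')\bmod p^k$. For such a pair, \eqref{eq-log} gives
\[
F_B(x)-F_B(x')\equiv F(x)-F(x')+b\Lambda(g(x)/g(x'))\bmod q .
\]
The right side does not involve $B$. So $(1-1/p)q^{-2n}M$ is a volume function of $(a,b,h)$, with integer parameters $(m,k)$. By Section~\ref{ssec-conclusion}, this completes the proof of Theorem~\ref{th-trace}, and hence of Theorem~\ref{th-main}.

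\section{Uniform stratifications for prime moduli}\label{sec-prime}

\begin{proof}[Proof of Theorem~\ref{th-prime}]
Take $\sG$ from Theorem~\ref{th-trace} with $g=1$, and set $b=0$. Let $Y_j$ be the union of the schemes
\[
H_1=\dots=H_j=0,\qquad \partial_{i_1}H_1\cdots\partial_{i_j}H_j\neq0,
\]
over all $i_1<\dots<i_j$ and all $H_1\in\sG_{i_1},\dots,H_j\in\sG_{i_j}$. These sets decrease with $j$. The Jacobian matrix of $H_1,\dots,H_j$ with respect to $h_{i_1},\dots,h_{i_j}$ is triangular and invertible, which proves (1).

For bounded $p$, part (2) follows from the Cauchy--Schwarz inequality. So let $p$ be large, and let $\bar y\in\Ff_p^{r+n}$ lie outside $Y_j$. Stratify $\Aa^{r+n}_\Zz$ by the vanishing or non-vanishing of the elements of $\sG$. After inverting a fixed integer, we can refine this so that the strata are smooth over $\Zz$. By Hensel's lemma, $\bar y$ then has a lift $y_0\in\Zz_p^{r+n}$ at which every $G\in\sG$ is either zero or a unit.

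For non-zero $G\in\sG$, let $e(G)$ be its order of vanishing at $y_0$. Since $\sG$ is stable under derivatives, the part of degree $e(G)$ of the Taylor expansion of $G$ at $y_0$ is non-zero modulo $p$. Choose $z\in\Zz_p^{r+n}$ at which none of these forms vanishes modulo $p$, and put $(a,h)=y_0+pz$. Then $v(G(a,h))=e(G)$ for all non-zero $G\in\sG$. In particular $h$ is regular.

Since $e(\partial_iG)\geq e(G)-1$, we have $\kappa_{p,i}(h)\leq1$. If equality holds, then $e(\partial_iG)=e(G)-1$ for some $G\in\sG_i$. Some derivative $H\in\sG_i$ of $G$, of order $e(G)-1$, then vanishes at $y_0$ while $\partial_iH(y_0)$ is a unit. As $\bar y\notin Y_j$, this happens for at most $j-1$ indices $i$. So $\kappa_p(h)\leq j-1$. The sum modulo $p$ depends only on $\bar y$, and Theorem~\ref{th-trace}(2) gives (2).

For (3), the fibre of $Y_j$ over $a\in\Zz^r$ is a union of smooth $\Zz$-schemes of relative dimension $n-j$. Its closure $X_{j,a}$ is therefore flat over $\Zz$, and all its fibres have dimension at most $n-j$. The generic fibre is a union of components, of dimension $n-j$, of boundedly many zero sets of polynomials $H(a,\cdot)$. These polynomials have bounded degree and logarithmic height $O(\log(2+|a|))$. By the arithmetic B\'ezout inequality~\cite[\S\,2.2]{KPS}, the same bounds hold for the primitive integral Chow form of the generic fibre.

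The reduction of this form modulo any prime is the Chow form of the specialized cycle. Evaluate it at $A_0\tilde h,\dots,A_{n-j}\tilde h$, where $\tilde h=(1,h)$ and the $A_i$ are generic alternating matrices. The coefficients of the result, as a polynomial in the entries of the $A_i$, are then integral polynomials in $h$ with zero set $X_{j,a}$, and they satisfy the required bounds.
\end{proof}

\end{document}
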